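\documentclass[11pt]{amsart}
\usepackage{amssymb}
\usepackage[margin=3cm]{geometry}
\usepackage[shortlabels]{enumitem}
\usepackage[colorlinks=true,allcolors=blue]{hyperref}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\D}{\mathcal D}
\newcommand{\F}{\mathcal F}
\newcommand{\I}{\mathcal I}
\newcommand{\T}{\mathcal T}
\newcommand{\E}{\mathcal E}
\newcommand{\eps}{\varepsilon}
\newcommand{\vs}{\varsigma}
\newcommand{\id}{\mathrm{id}}

\theoremstyle{plain}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{prop}[lemma]{Proposition}
\newtheorem{theoalph}{Theorem}
\renewcommand{\thetheoalph}{\Alph{theoalph}}
\newtheorem{coralph}[theoalph]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[lemma]{Remark}
\newtheorem{defi}[lemma]{Definition}
\numberwithin{equation}{section}

\begin{document}

\title[One horseshoe determines almost every analytic billiard]{One horseshoe determines almost every analytic billiard, in every dimension}
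\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that almost every billiard table in $\R^d$, $d\ge2$, with connected real-analytic boundary is determined, among all such tables, by the lengths of the periodic orbits in a single horseshoe. The horseshoe may be arbitrarily thin. It has to be invariant under time reversal and to contain a $2$-periodic orbit with real multipliers. No convexity, spatial symmetry or pinching is assumed. Almost every analytic convex body has such a horseshoe. The same method shows that, in every dimension, the marked length spectrum determines almost every analytic open dispersing billiard without eclipse.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction, statement of the results}

A \emph{rigidity} problem for a hyperbolic system of geometric origin has two parts. One first asks whether periodic data determine the dynamics up to a smooth change of coordinates, and then whether this change of coordinates comes from an isometry.

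For contact Anosov flows in dimension three, the first part is due to Feldman--Ornstein \cite{FO}. Hamenst\"adt and Gogolev--Rodriguez Hertz treated higher dimensions under pinching assumptions (see \cite{GRH}). Florio--Leguil \cite{FL} extended the three-dimensional theorem to basic sets. They deduced that two planar billiards with the same lengths on a horseshoe are smoothly conjugate there, in Whitney's sense. The geometric consequences of this conjugacy were left open.

For geodesic flows, the second part was settled on negatively curved surfaces by Otal \cite{Ot} and Croke \cite{Cr}, and locally in all dimensions by Guillarmou--Lefeuvre \cite{GL}. Finamore--Leguil \cite{FiL} obtained an analogue for Sinai billiards, with an enriched spectrum. These proofs integrate over the phase space. A horseshoe has measure zero, and such arguments are not available.

For analytic billiards, one can try instead to recover the Taylor series of the boundary from the Birkhoff normal form at a $2$-periodic orbit. The normal form has too few coefficients, and symmetries have been used to make up the difference. Colin de Verdi\`ere \cite{CdV} treated convex planar tables with two axes of symmetry; see \cite{DKW} for deformations with one axis. Following \cite{BDKL}, De Simoi--Kaloshin--Leguil \cite{DKL} proved marked length spectral determination within a generic class of planar open billiards in which a pair of obstacles has two axes of symmetry. They asked whether the mirror symmetry of this pair can be removed \cite[Question 1]{DKL}. Osterman \cite{Os} showed that, in the plane, the lengths determine the dynamics near a homoclinic orbit, and that they determine the third obstacle once two are known. He also cites an unpublished manuscript on generic analytic convex domains, which we have not seen.

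In this paper we solve the geometric problem for almost every analytic table, in every dimension and without symmetry. The second table is an \emph{arbitrary} analytic one. The statement is an almost sure one: we do not identify the exceptional set, which is non-empty for $d\ge3$ (Remark \ref{rem:null}).

\subsection{Preliminaries}

Let $d=m+1\ge2$. A \emph{table} is a closed domain $\D\subset\R^d$, bounded or not, whose boundary is a compact real-analytic hypersurface. We denote by $\F$ its billiard map and by $\I$ the time reversal, so that $\I\F\I=\F^{-1}$.

We represent a collision by its incoming oriented line $z=(\theta,q)$, where $|\theta|=1$ and $q\perp\theta$. The space of lines carries the forms $\beta=q\cdot d\theta$ and $\omega=d\beta$. Near a non-tangential collision, let $X(z)$ be the impact point and $T(z)=(\theta^+,q^+)$ the reflected line. Locally $\F=T$, and $T$ depends only on the germ of $\partial\D$ at the impact point. Since $\theta^+-\theta$ is normal to $\partial\D$,
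\begin{equation}\label{exact}
T^*\beta-\beta=dH,\qquad H:=X\cdot(\theta^+-\theta).
\end{equation}
Summation by parts shows that the length of a periodic orbit is $-\sum_jH(z_j)$.

\begin{defi}
A \emph{horseshoe} is an infinite, compact, transitive, locally maximal hyperbolic set $\Lambda$ of $\F$ whose trajectories are nowhere tangent to $\partial\D$. A pair $(\Lambda,p)$ is \emph{admissible} if $\I(\Lambda)=\Lambda$, the point $p\in\Lambda$ has period $2$, and $D\F^2(p)$ has real eigenvalues. The last condition is automatic for $d=2$.

Two tables $\D,\D'\subset\R^d$ are \emph{iso-length-spectral} on horseshoes $\Lambda,\Lambda'$ if some homeomorphism $\Lambda\to\Lambda'$ intertwines both the billiard maps and the time reversals, and preserves the lengths of periodic orbits. Corresponding objects for $\D'$ are marked by a prime.
\end{defi}

\begin{defi}[Random tables]
Fix any table $\D_0$, with boundary $S_0$ and unit normal $\mathbf n_0$. Fix $\delta_0>0$ such that $(x,t)\mapsto x+t\mathbf n_0(x)$ embeds $S_0\times(-\delta_0,\delta_0)$. Fix $s,\varrho>0$ with $\varrho\max_{S_0}|x|<1$, and set
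\[
g(x):=s\sum_{\alpha\in\mathbb N^d}\varrho^{|\alpha|}\gamma_\alpha x^\alpha ,
\]
where the $\gamma_\alpha$ are independent standard Gaussian variables. Almost surely, $g$ is holomorphic on a fixed complex neighborhood of $S_0$. When $\max_{S_0}|g|<\delta_0$, let $\D_g$ be the perturbation of $\D_0$ bounded by $\{x+g(x)\mathbf n_0(x):x\in S_0\}$. \emph{Almost every table} means $\D_g$ for almost every such $g$.
\end{defi}

The results hold for every choice of $\D_0,s,\varrho$. In particular, the tables they cover are dense.

\subsection{Length spectral determination on horseshoes}

\begin{theoalph}\label{thmA}
Almost every table $\D$ has the following property. Let $(\Lambda,p)$ be admissible, and let $\D'$ be any table such that $\D,\D'$ are iso-length-spectral on $\Lambda,\Lambda'$. Then some isometry of $\R^d$ maps the components of $\partial\D$ hit by the orbit of $p$ onto the corresponding components of $\partial\D'$. In particular, if the boundaries are connected, $\D$ and $\D'$ are congruent.
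\end{theoalph}

The proof has three steps. In Section \ref{sec:formal} we recover the dynamics, to infinite order, along the orbits homoclinic to $p$. This follows the planar arguments of \cite{DKL,Os}. In particular, the use of periodic orbits with two excursions is Osterman's. In higher dimension we must also exclude resonances and degeneracies of $\D'$. In Section \ref{sec:vertical} we show that the conjugacy is an isometry if it sends collisions with a common impact point to collisions with a common impact point. In Section \ref{sec:count} we show that the opposite case has probability zero: it would force the Taylor polynomials of $\partial\D$ at many points to depend, with superexponential accuracy, on too few parameters. This count is in the spirit of the entropy method for superpositions of functions \cite{VH}.

\subsection{Open dispersing billiards without eclipse}

Let $\D$ be the exterior of at least three disjoint analytic convex bodies $\mathcal O_1,\mathcal O_2,\dots$ with positive definite second fundamental forms. Assume that the convex hull of any two of them misses the others. The trapped set is then a horseshoe. Its orbits correspond bijectively to the sequences of obstacles without consecutive repetitions \cite{Ik,PS}. The \emph{marked length spectrum} assigns to each periodic sequence the length of its orbit.

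\begin{coralph}\label{corB}
For almost every table $\D$ of this kind, any table $\D'$ of this kind with the same marked length spectrum is congruent to $\D$.
\end{coralph}

Thus, for almost every table, both symmetries in \cite{DKL} can be removed, as can the restriction to the plane.

\begin{remark}\label{rem:null}
For $d\ge3$, the word ``almost'' is necessary. If all obstacles are symmetric about one hyperplane, then uniqueness of the orbit with a given code confines the trapped set to that hyperplane. The spectrum then sees only the sections of the obstacles.
\end{remark}

\subsection{Convex billiards}

\begin{coralph}\label{corC}
Almost every convex table $\D\subset\R^d$ has a unique diameter $p$, and $p$ belongs to an admissible pair $(\Lambda,p)$. Any convex table which is iso-length-spectral to $\D$ on such a horseshoe is congruent to $\D$.
\end{coralph}

In the plane, transverse homoclinic orbits for generic analytic convex tables were obtained, for all rational rotation numbers, in \cite{BFLS}.

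\section{Formal conjugacy along homoclinic orbits}\label{sec:formal}

\subsection{Normal charts}\label{ss:charts}

Let $p$ be a hyperbolic point of period $2$ whose chord has length $\ell$. Near $p$, put $F:=\F^2$ and $R:=\I$. Then $R$ is an antisymplectic involution fixing $p$, and $RFR=F^{-1}$. Let $\lambda_1,\dots,\lambda_m$ be the expanding eigenvalues of $DF(p)$, ordered by increasing modulus. We call $p$ \emph{non-resonant} if the numbers $\log|\lambda_i|$ are linearly independent over $\mathbb Q$. The $\lambda_i$ are then real and simple. Products of vectors are understood componentwise, unless written with a dot.

We use the symplectic Sternberg theorem \cite{St,BLW}: \emph{two $C^\infty$ symplectic germs with a hyperbolic fixed point and the same Taylor series are conjugate by a $C^\infty$ symplectic germ tangent to the identity to infinite order.}

A non-resonant $p$ has a \emph{normal chart}. This is a smooth local parametrization $\Phi$ by $(x,y)\in\R^{2m}$, with $\Phi(0)=p$ and $\Phi^*\omega=\sum dy_i\wedge dx_i$, such that
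\[
\Phi^{-1}F\Phi=B,\qquad B(x,y)=\big(\lambda e^{\nabla Q(I)}x,\ \lambda^{-1}e^{-\nabla Q(I)}y\big),\qquad I_i=x_iy_i,\quad Q=O(|I|^2),
\]
and such that the Taylor series of $\Phi^{-1}R\Phi$ is $R_0(x,y)=(\vs y,\vs x)$ for some $\vs\in\{\pm1\}^m$.

Indeed, scale the eigenvectors so that $DR(p)=R_0$, and put $F$ in formal Birkhoff normal form. The formal symplectic map $R_0R$ is tangent to the identity and commutes with $B$, so it is the time-one map of a Hamiltonian $f(I)$. Conjugating by the time-$\frac12$ map turns $R$ into $R_0$. Sternberg's theorem then gives $\Phi$, for any smooth $Q$ with the right Taylor series.

The Taylor series of $\Phi$ at $0$ determines its jets along both axes. This follows from $\Phi=F^n\Phi B^{-n}$: derivatives of $F^n$ and $B^{-n}$ of a fixed order grow at most exponentially, whereas a flat error at $B^{-n}(x,0)$ decays faster than every exponential. In particular, $\Phi^{-1}R\Phi=R_0$ to infinite order along the axes.

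The \emph{vertical plane} at a collision is $V:=\ker dX$. At a perpendicular collision it is the $(-1)$-eigenspace of $D\I$. Computing this eigenspace for $R$ and for $FR=\F\I\F^{-1}$, we find that the vertical plane at $\F^j(p)$, transported to $p$, is
\begin{equation}\label{vert}
\{y=-\vs\lambda^jx\},\qquad j\in\Z .
\end{equation}
These planes are transverse to each other and to the axes. In particular, $X$ embeds the local invariant manifolds. So the impact points far out in one tail of a homoclinic orbit are pairwise distinct, and distinct from the endpoints of $p$.

\subsection{Periodic approximations of homoclinic orbits}

Let $p$ be non-resonant and belong to a horseshoe $\Lambda=\I(\Lambda)$. On an orbit $w\subset\Lambda$ homoclinic to the orbit of $p$, choose an \emph{exit point} $(x^w,0)$ and an \emph{entry point} $(0,y^w)$ in the chart. Following $w$ from the first to the second is an \emph{excursion}. It defines a symplectic germ $G_w\colon(\xi,a)\mapsto(b,\eta)$. Since $w$ is transverse, $(a,b)$ are local coordinates, and there is a function $\Sigma_w(a,b)$, with invertible mixed Hessian, such that
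\begin{equation}\label{exc}
\xi=\partial_a\Sigma_w(a,b),\qquad\eta=\partial_b\Sigma_w(a,b).
\end{equation}

An orbit is \emph{symmetric} if it has a perpendicular collision. Symmetric homoclinic orbits $h$ exist in $\Lambda$: shadow any homoclinic orbit followed by its reverse. For such an $h$ we take the entry point to be the reverse of the exit point. Then $y^h=\vs x^h$, and $\Sigma_h(a,b)=\Sigma_h(\vs b,\vs a)$ as Taylor series.

A \emph{passage} of length $n$ consists of $n$ iterates of $B$, from a point $(b,\eta)$ to a point $(\xi,a)$. With $\tau_i:=\lambda_i^{-n}$, its equations are
\begin{equation}\label{pass}
b=E\xi,\qquad a=E\eta,\qquad E=\tau e^{-n\nabla Q(I)},\qquad I=E\xi\eta .
\end{equation}

Concatenate finitely many excursions by long passages of comparable lengths. We either close up cyclically, or impose $a=0$ in the first excursion and $b=0$ in the last. By the implicit function theorem, \eqref{exc}--\eqref{pass} determine all the unknowns $\xi,\eta,E/\tau$ as smooth functions of the small parameters $\tau,n\tau$ of the passages. This gives a periodic or homoclinic orbit in $\Lambda$. Its coordinates have asymptotic \emph{expansions} in powers of the $\tau$'s, with coefficients polynomial in the passage lengths.

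Expansions with one passage are unique, by linear independence of exponential polynomials. The same holds for two passages: first fix $n_2-n_1$, then vary it.

\begin{lemma}\label{lem:length}
Put $P_n(\xi,\eta):=\sum_iI_i+n(I\cdot\nabla Q-Q)$, with $I$ given by \eqref{pass}. For suitable additive constants in the $\Sigma_w$, the length $\mathcal L$ of a periodic concatenation satisfies
\begin{equation}\label{length}
2\ell\sum_{\rm passages}n-\mathcal L=\sum_{\rm excursions}\Sigma_w(a,b)+\sum_{\rm passages}\big(P_n(\xi,\eta)-a\cdot\xi-b\cdot\eta\big).
\end{equation}
\begin{enumerate}[(i)]
\item A passage from $w$ to $\bar w$ contributes $\sum_i\tau_iy_i^wx_i^{\bar w}$ to the part of \eqref{length} of degree one in $\tau$.
\item Change the $\Sigma_w$ and $Q$ by terms of order $k\ge2$, with parts $\delta\Sigma_w,\delta Q$ of degree $k$. Then the expansion is unchanged below degree $k$. In degree $k$ it changes by $\sum\delta\Sigma_w(a,b)-\sum n\,\delta Q(I)$, where $a,b,I$ are replaced by their terms of degree one.
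\end{enumerate}
\end{lemma}

\begin{proof}
The maps $B$ and $G_w$ change the form $y\cdot dx$ by $d(I\cdot\nabla Q-Q)$ and $d(\Sigma_w-a\cdot\xi)$ respectively. Also, $\Phi^*\beta-y\cdot dx$ is exact. By \eqref{exact}, up to a coboundary, the sum of $H$ is $I\cdot\nabla Q-Q-2\ell$ over an iterate of $B$, and $\Sigma_w-a\cdot\xi$ over an excursion. As $a\cdot\xi=b\cdot\eta=\sum I_i$ in each passage, \eqref{length} follows.

Differentiating \eqref{pass} gives $dP_n=a\cdot d\xi+b\cdot d\eta$. It also shows that a variation $\dot Q$ produces the variation $-n\dot Q(I)$ of $P_n$. Hence the orbit is a critical point of the right side of \eqref{length}, viewed as a function of independent variables $a,b,\xi,\eta$. Its derivative with respect to a parameter can therefore be computed with these variables frozen. This gives (i). Applied to a linear interpolation of the data, it gives (ii).
\end{proof}

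\subsection{Almost sure non-degeneracy}

\begin{lemma}\label{lem:generic}
Almost every table has the following properties, for all admissible $(\Lambda,p)$.
\begin{enumerate}[(G1)]
\item For some $\nu$, one has $\big|\sum k_i\log|\lambda_i|\big|\ge\nu^{-1}|k|^{-\nu}$ for all $k\in\Z^m\setminus\{0\}$.
\item For every symmetric homoclinic orbit $h\subset\Lambda$, all components of $x^h$ are non-zero.
\item No component of the boundary lies in a quadric.
\end{enumerate}
\end{lemma}

\begin{proof}
If $\Xi$ is a $C^1$ submersion from an open subset of $C^k(S_0)$ to $\R^n$, then $\Xi(g)$ almost surely avoids any given null set. Indeed, polynomials are dense in $C^k(S_0)$, so $\Xi$ is locally a submersion in finitely many $\gamma_\alpha$, and Fubini's theorem applies. Hyperbolic periodic orbits and their transverse homoclinic orbits persist under perturbation, and by separability countably many local continuations cover all of them.

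(G1) Let $\mathsf K_i=\mathrm{Id}+\ell\,\mathrm{II}_i$, $i=0,1$, where $\mathrm{II}_i$ are the second fundamental forms at the endpoints of $p$, positive on dispersing walls. The Jacobi equation is $s_{j+1}+s_{j-1}=2\mathsf K_js_j$. Thus
\begin{equation}\label{mult}
\lambda_i+\lambda_i^{-1}=4\kappa_i-2,\qquad \kappa_i\text{ the eigenvalues of }\mathsf K_0\mathsf K_1 .
\end{equation}
The map $g\mapsto(\mathsf K_0,\mathsf K_1)$ is a submersion. The map sending this pair to the characteristic polynomial of the product is polynomial, and its image has interior, so it pulls back null sets to null sets. Finally, non-Diophantine vectors form a null set.

(G2) The coordinate $x$ linearizes $F$ on the unstable manifold. Only finitely many non-resonance conditions are involved, so with a local choice of normalization $x^h$ depends $C^1$ on $g\in C^k$, for $k$ large. Let $h_0$ be the perpendicular collision. For $j\ll0$, the point $X(h_j)$ is hit only once by $(h_i)_{i\le0}$. Let $\Gamma$ be the Lagrangian manifold of lines near $h_j$ which arrive perpendicularly at time $0$. It is transverse to $E^u$, because $D\I$ exchanges $E^u$ and $E^s$ at $h_0$. For $j\ll0$ its tangent plane is therefore close to $E^s$, and so transverse to $V$.

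Tilt the boundary near $X(h_j)$ without moving that point. This does not affect the unstable manifold or its linearization near $h_j$, and it displaces $\Gamma$ by an arbitrary vector of $V$. So $g\mapsto x^h$ is a submersion.

(G3) In the tubular neighborhood of a component of $S_0$, choose $\binom{d+2}2$ points on distinct normals which lie on no quadric. The determinant expressing this condition is a non-zero polynomial in their heights. It is therefore almost surely non-zero when the heights are given by $g$.
\end{proof}

\subsection{Matching the normal forms using periodic data}

From now on, $\D$ satisfies (G1)--(G3), and $\D',\Lambda,p$ are as in Theorem \ref{thmA}. Clearly $\ell=\ell'$. We choose exit and entry points at the same times for both tables. By uniqueness of shadowing, concatenations correspond to concatenations.

\begin{lemma}\label{lem:competitor}
The point $p'$ is non-resonant. Moreover, for some symmetric homoclinic orbit $h$, all components of $x^{h'}$ are non-zero.
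\end{lemma}

\begin{proof}
For a symmetric $h$, consider the periodic orbit made of one excursion $h$ and one passage of length $n$. By (G2) and Lemma \ref{lem:length}(i),
\begin{equation}\label{allfreq}
\text{each }\lambda_i^{-n}\text{ occurs in the expansion of its length.}
\end{equation}

\emph{Non-resonance.} Take analytic symplectic coordinates at $p'$ in which the unstable and stable manifolds are $\{y=0\}$ and $\{x=0\}$. For large $k$, the manifold $F'^k(\operatorname{Fix}R')$ is locally a graph $y=\nabla u_k(x)$. Here $u_k$ tends to $0$ exponentially, in the Banach space of bounded holomorphic functions on a small ball which vanish to second order at $0$. The graph transform $u_k\mapsto u_{k+1}$ is holomorphic near $0$. Its derivative is composition with the contraction $F'^{-1}|_{y=0}$. This operator is compact, and its non-zero eigenvalues are monomials $\lambda'^{-\alpha}$.

It follows that $u_k$ has an asymptotic expansion $\sum c_\alpha(k)\lambda'^{-k\alpha}$ with polynomial coefficients. Indeed, an expansion of $u_k$ with a given exponential error yields an expansion of the nonlinear term whose error is better by a fixed exponential factor. One then solves the linear recurrence, after splitting off the finitely many eigenvalues above the new error rate, and iterates.

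For $n=2k$, half of our periodic orbit of $\D'$ starts on $\operatorname{Fix}R'$, makes $k$ iterates, and then makes a fixed number of reflections, the last one perpendicular. Its length minus $2k\ell$ is a holomorphic function of $u_k$, and so has an expansion of the same kind. By \eqref{allfreq}, each $\lambda_i^2$ is a monomial in the $\lambda_j'$. Thus the $m$ numbers $\log|\lambda'_j|$ are independent over $\mathbb Q$.

\emph{Non-zero components.} We can now use a normal chart for $\D'$. In this paragraph we drop the primes. Choose a symmetric $h$ for which $Z:=\{i:x_i^h=0\}$ has minimal cardinality, and write $\Sigma=\Sigma_h$. Consider the symmetric homoclinic orbit made of three excursions $h$ and two passages of length $n$. Let its first passage go from $(b,\eta)$ to $(\xi,a)$. Its exit coordinate $\partial_a\Sigma(0,b)$ tends to $x^h$. By minimality, $\partial_{a_Z}\Sigma(0,b)=0$ for large $n$.

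Set $\tau_Z=0$ in the expansions. Then $a_Z=b_Z=0$, while for $i\notin Z$ both $a_i$ and $b_i$ become $\tau_i$ times an invertible series. Such a substitution is injective on power series in the variables with $i\notin Z$. So $\partial_{a_Z}\Sigma(0,b)$ vanishes formally on $\{b_Z=0\}$. As the mixed Hessian is invertible, this series is an invertible matrix times $b_Z$. Hence the full expansion of $b_Z$ vanishes, and so does that of $\xi_Z$.

The middle excursion is symmetric, so $\xi=(\partial_a\Sigma)(a,\vs a)$ as expansions. The same substitution shows that $(\partial_{a_Z}\Sigma)(a,\vs a)$ vanishes formally on $\{a_Z=0\}$. For the periodic orbit in \eqref{allfreq}, the expansions satisfy $\xi=(\partial_a\Sigma)(a,\vs a)$ and $a=E\vs\xi$. Therefore $\xi_Z=O(\tau)\xi_Z$, which forces $\xi_Z=0$. The remaining equations do not contain $\tau_Z$, so neither does the expansion of the length. Since \eqref{allfreq} requires $m$ independent frequencies, $Z=\emptyset$.
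\end{proof}

\begin{prop}\label{prop:formal}
The normal charts can be chosen so that $B=B'$, $\vs=\vs'$, and, for every homoclinic orbit $w\subset\Lambda$, the germs $G_w$ and $G_{w'}$ have the same base point and the same Taylor series.
\end{prop}

\begin{proof}
Take $h$ from Lemma \ref{lem:competitor}. Now \eqref{allfreq} holds for both tables, so $\lambda$ and $\lambda'$ generate the same free abelian monoid. Hence $\lambda=\lambda'$. The terms of degree one give $\vs_i(x_i^h)^2=\vs_i'(x_i^{h'})^2$. So $\vs=\vs'$, and after changes of sign $(x_i,y_i)\mapsto-(x_i,y_i)$ we have $x^h=x^{h'}$.

Suppose that $(\Sigma_h,Q)$ and $(\Sigma_{h'},Q')$ agree below degree $k\ge2$. Use two excursions $h$ and passages of lengths $n_1,n_2$, with parameters $\tau^{(1)},\tau^{(2)}$. By Lemma \ref{lem:length}(ii) and the symmetry of $\Sigma_h$, the differences in degree $k$ satisfy
\[
2\,\delta\Sigma_h(\tau^{(1)}y^h,\tau^{(2)}x^h)-n_1\,\delta Q(\tau^{(1)}x^hy^h)-n_2\,\delta Q(\tau^{(2)}x^hy^h)=0 .
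\]
All components of $x^h,y^h$ are non-zero, so $\delta Q=0$ and $\delta\Sigma_h=0$. By induction the Taylor series agree, and we may choose $Q'=Q$.

For a general $w$, use one excursion $w$ and one excursion $h$. Part (i) of the lemma gives $x^w=x^{w'}$ and $y^w=y^{w'}$. Part (ii) gives $\delta\Sigma_w(\tau^{(1)}y^h,\tau^{(2)}x^h)=0$ in each successive degree.
\end{proof}

Put $\Psi:=\Phi'\circ\Phi^{-1}$. Along a homoclinic orbit $w=(z_j)$, transport $\Psi$ by the dynamics from the exit point. This defines germs $\Psi_j$ sending $z_j$ to $z_j'$. By the proposition, transport from the entry point gives the same Taylor series.

\section{Image of the vertical planes by the conjugacy}\label{sec:vertical}

Near $p$, let $X_0=X$ and $X_{-1}=X\circ\F^{-1}$ be the two ends of the chord, and let $V_i=\ker dX_i$. By \eqref{vert}, $\Psi_*V_i=V_i'$ at $p'$. We say that $\Psi$ \emph{preserves the verticals} if these plane fields agree to infinite order at $p'$, for both $i=0$ and $i=-1$.

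\subsection{When the verticals are preserved}

The linear algebra in the next proof is the classical argument relating bipartite frameworks to quadrics; compare \cite{BR}.

\begin{prop}\label{prop:isom}
If $\Psi$ preserves the verticals, the conclusion of Theorem \ref{thmA} holds. After moving $\D'$ by an isometry, $\Psi=\id$ to infinite order at $p$.
\end{prop}

\begin{proof}
We work with Taylor series. There are formal diffeomorphisms $\phi,\psi$ between the boundary germs such that $X_0'\circ\Psi=\phi\circ X_0$ and $X_{-1}'\circ\Psi=\psi\circ X_{-1}$. In the coordinates $(u,v)=(X_0,X_{-1})$, the form $\omega$ is, up to sign, the mixed Hessian of $|u-v|$. Since $\Psi$ is symplectic,
\[
|\phi(u)-\psi(v)|-|u-v|=f_1(u)+f_2(v).
\]
The manifold $\operatorname{Fix}R$ is parametrized by $u$, and $\Psi$ maps it to $\operatorname{Fix}R'$. On it, both distances are critical in $u$. Hence $f_1$ is constant. Using $FR$ in the same way, $f_2$ is constant. As $\ell=\ell'$, we obtain $|\phi(u)-\psi(v)|=|u-v|$.

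Let $u_0,v_0$ be the endpoints of $p$. Squaring and taking mixed differences gives
\[
(\phi(u)-\phi(u_0))\cdot(\psi(v)-\psi(v_0))=(u-u_0)\cdot(v-v_0).
\]
No germ of a compact analytic hypersurface lies in a hyperplane. So the Taylor coefficients of each of the four factors span $\R^d$. Thus, for some invertible matrix $\mathsf A$,
\[
\phi(u)=\phi(u_0)+\mathsf A(u-u_0),\qquad\psi(v)=\psi(v_0)+\mathsf A^{-\top}(v-v_0).
\]
With $e=u_0-v_0$ and $e'=\phi(u_0)-\psi(v_0)$, we get $|\mathsf A(u-u_0)+e'|^2=|u-u_0+e|^2$ on a whole component of $\partial\D$. By (G3) this holds on $\R^d$. Hence $\mathsf A$ is orthogonal and $\mathsf Ae=e'$. So $\phi$ and $\psi$ are restrictions of one isometry. By analyticity, it matches the entire components.
\end{proof}

\subsection{When the verticals are not preserved}

Let $L$ bound the norms of $D\F^{\pm1}$ on $\Lambda$ and of $D\F'^{\pm1}$ on $\Lambda'$. For a homoclinic orbit $w=(z_j)$, let $W_j$ be the annihilator of $V(z_j)$, pulled back to $z_0$ by the dynamics. Let $W_j'$ be the annihilator of $V'(z_j')$, pulled back to $z_0'$ and then to $z_0$ by $D\Psi_0$. These are $m$-dimensional subspaces of one space of dimension $2m$.

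\begin{prop}\label{prop:targets}
Suppose that $\Psi$ does not preserve the verticals. There is $c_0>0$ such that, for every $K$, there exist a homoclinic orbit $w=(z_j)\subset\Lambda$, disjoint finite sets $\T,\E\subset\Z$, and $\sigma>0$ with the following properties.
\begin{enumerate}[(T1)]
\item $|\T|\ge3|\E|+K$.
\item For $k\in\T$, the point $X(z_k)$ is at distance at least $c_0$ from the endpoints of $p$, and at least $\sigma$ from every $X(z_j)$ with $j\ne k$.
\item Among the spaces $W_k$ $(k\in\T)$ and $W_j'$ $(j\notin\E)$, any two with different indices $i,j$ have smallest angle at least $\sigma L^{-2\max(|i|,|j|)}$.
\item For $k\in\T$, the largest principal angle between $W_k$ and $W_k'$ is at least $\sigma$.
\end{enumerate}
\end{prop}

\begin{proof}
There are $\sigma_0>0$ and a neighborhood $\mathcal U$ of the orbit of $p$ in $\Lambda$ with the following property, for both tables. If an orbit lies in $\mathcal U$ at two different times, then the vertical plane at one time, transported to the other, makes an angle at least $\sigma_0$ with the vertical plane there. Indeed, $V$ is uniformly transverse to $E^s$ and $E^u$ near the orbit of $p$. By hyperbolicity this settles all large time differences. The finitely many others follow from \eqref{vert} after shrinking $\mathcal U$.

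Fix a symmetric homoclinic orbit $h$, with $h_0$ perpendicular. Let $w$ be the homoclinic orbit made of $r$ excursions $h$, with passages of lengths $n_l=\lfloor\chi_ln\rfloor$ and $n$ large. Here $1<\chi_1<\dots<\chi_{r-1}<2$ are such that all the numbers $\chi_l\log|\lambda_i|$ are independent over $\mathbb Q$. The coordinates $(a,b)$ of the $l$-th excursion satisfy
\begin{equation}\label{sizes}
a_i\sim y_i^h\lambda_i^{-n_{l-1}},\qquad b_i\sim x_i^h\lambda_i^{-n_l},
\end{equation}
except that $a=0$ for $l=1$ and $b=0$ for $l=r$. Let $\E$ be the set of times at which $w$ is outside $\mathcal U$. Then $|\E|\le r_0r$, where $r_0\ge1$ depends only on $h$ and $\mathcal U$.

Choose $i\in\{0,-1\}$ such that the difference between $\Psi_*V_i$ and $V_i'$ is not flat at $p'$. It is then not flat at nearby points either. Choose $4r_0$ very negative times at which $h$ is near $p$, shift them by $i$, and call the resulting collisions \emph{marked}. By taking them early enough, we ensure the following for each marked $h_j$:
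\begin{itemize}
\item $h_j$ and $h_{-j}$ are interior to $\mathcal U$;
\item $D\Psi_jV(h_j)$ is within angle $\sigma_0/3$ of $V'(h_j')$;
\item the point $X(h_j)$ is hit by $h$ only at the times $\pm j$;
\item a stable vector along $h$ moves the impact point at least twice as much at time $j$ as at time $-j$.
\end{itemize}
These choices do not depend on $r$, and they determine $c_0$. Let $\T$ consist of the times of $w$ which shadow a marked collision in the copies $l=3,\dots,r-1$ of $h$. Then $|\T|=4r_0(r-3)$, so (T1) holds for large $r$. Fix such an $r$ and let $n\to\infty$.

The only impact points of $w$ near a marked $X(h_j)$ are those which shadow $h_{\pm j}$. In the $l$-th copy, their distance to $X(h_j)$ has order $|\lambda_1|^{-n_{l-1}}$ if $l\ge2$, and $|\lambda_1|^{-n_1}$ if $l=1$. This separates each copy with $l\ge3$ from all the others. Within such a copy $|b|\ll|a|$, so the displacement from $h$ is asymptotically a stable vector. The last item above then separates its two visits. This proves (T2) for some $\sigma$.

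By Proposition \ref{prop:formal}, $w$ and $w'$ have the same exit coordinates. Their passages are governed by the same map $B$. Their excursions are governed by $G_h$ and $G_{h'}$, which differ by a flat map and are evaluated exponentially close to its base point. Errors are amplified at most exponentially in $n$. So, at the times when $w$ is near $p$, the $1$-jets of $\Psi_j$ and $\Psi$ at $z_j$ agree up to $O(e^{-Cn})$ for every $C$. With the choice of $\mathcal U$ and the second item above, this gives (T3).

Finally, near a marked collision, the difference between $\Psi_*V_i$ and $V_i'$ is a non-flat function of $(a,b)$. By \eqref{sizes} and (G2), distinct monomials in $(a,b)$ decay at distinct exponential rates. One monomial therefore dominates, and the difference is bounded below by a fixed exponential. This exceeds the error just estimated. Hence $W_k\ne W_k'$ for $k\in\T$, which is (T4).
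\end{proof}

\section{Counting jets: end of the proof of Theorem \ref{thmA}}\label{sec:count}

\subsection{Configurations}

A \emph{configuration} consists of tables $\D=\D_g$ and $\D'$ as above, their normal charts, and an orbit $w$ satisfying (T2)--(T4). It has \emph{type} $(\nu,\sigma,\T,\E)$, where $\nu\ge2$ and $1/\sigma$ are integers, if the following also hold.
\begin{itemize}
\item $|g|\le\delta_0-1/\nu$ on $S_0$, and $|g|\le\nu$ on a fixed complex neighborhood of $S_0$. Both boundaries lie in the ball of radius $\nu$. Their germs are graphs over the tangent planes, of functions holomorphic and bounded by $\nu$ on complex balls of radius $1/\nu$.
\item The trajectories of $\Lambda,\Lambda'$ meet the boundaries at angles at least $1/\nu$. Moreover $L\le\nu$, $c_0\ge1/\nu$, and (G1) holds with this $\nu$.
\item $\|D\Psi_0^{\pm1}\|\le1/\sigma$. Put $\mu:=e^{-1/(2\nu)}$. For $|j|\ge1/\sigma$, the collisions $z_j,z_j'$ are within $\mu^{|j|}/\sigma$ of the orbits of $p,p'$. Those near $p,p'$ lie in the charts and have normal coordinates at most $\mu^{|j|}/\sigma$.
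\end{itemize}

\begin{prop}\label{prop:null}
For each $\nu$ there is $K(\nu)$ such that, if $|\T|\ge3|\E|+K(\nu)$, then for every $\sigma$ the functions $g$ which occur in a configuration of type $(\nu,\sigma,\T,\E)$ form a null set.
\end{prop}

\begin{proof}[Proof of Theorem \ref{thmA}]
Discard the null set of Lemma \ref{lem:generic} and the countably many null sets of Proposition \ref{prop:null}. Suppose that, for some $\D'$, the map $\Psi$ does not preserve the verticals. Since $c_0$ does not depend on $K$, we can first choose $\nu$, then apply Proposition \ref{prop:targets} with $K=K(\nu)$, and finally choose $\sigma$. This produces a discarded configuration. So $\Psi$ preserves the verticals, and Proposition \ref{prop:isom} applies.
\end{proof}

It remains to prove Proposition \ref{prop:null}. Fix a type. From now on, constants $C,C_i,c,c_1,c_2$ depend \emph{only on $\nu$ and on the random model}. Let $A$ be an integer, to be chosen at the end, and let $N=AM\to\infty$. How large $N$ must be may depend on $A$ and on the whole type. Set
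\[
J:=\lfloor c_1\log N\rfloor,\qquad\eps:=N^{-c_2N},
\]
where $c_1,c_2\in(0,\frac12)$ are such that, for large $N$,
\begin{equation}\label{J}
\nu^{2J}\le N^{1/10},\qquad\mu^J/\sigma\le N^{-3c_2}.
\end{equation}
We write $\eps_*$ for any bound of the form $\eps N^{CM}$. Jets are compared through their Taylor coefficients. As $C^N\le N^M$ for large $N$, Cauchy's estimates show that $\eps_*$-closeness of boundary jets of order at most $N$ survives moving the base point by $\eps$. It also survives a change of the analytic coordinates in which the boundaries are graphs.

Call a holomorphic germ \emph{tame} if it and its inverse are defined on balls of radius $N^{-C}$, with Lipschitz constants at most $N^C$. Reflections have such bounds with $C$ in place of $N^C$. So a composition of $C\log N$ reflections and boundedly many tame germs is tame. We will use the following fact.
\begin{itemize}
\item[$(*)$] If corresponding factors of two such compositions have $\eps_*$-close $(M-1)$-jets at their base points, then so do the compositions and their inverses.
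\end{itemize}
To see this, replace the factors by their Taylor polynomials, compare the compositions on a ball of radius $N^{-C}$, and apply Cauchy's estimates.

\subsection{Dependence of normal charts on the table}

Normal charts need not be analytic, but their jets of order $M$ are well controlled.

\begin{lemma}\label{lem:tail}
There is $C$ such that the Taylor polynomial of degree $M$ of $\Phi$ is tame at every point $\zeta$ of an axis with $|\zeta|\le N^{-C}$. Suppose that, for two configurations, the boundary graphs differ by at most $\eps_*$ on complex balls of radius $1/N$ around the endpoints of $p$, and that $D\Phi(0)$ and $\zeta$ differ by at most $\eps$. Then the two polynomials are $\eps_*$-close. The same holds for $\Phi'$.
\end{lemma}

\begin{proof}
Let $q=C_1M$, with $C_1$ large. Use linear coordinates in which $D\Phi(0)=\mathrm{Id}$, and write $F=F_0+f$ with $F_0$ linear.

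\emph{Step 1: the Taylor series at $0$.} Write $\Phi=\id+\phi$ and $B^{-1}=(\id+\psi)\circ F_0^{-1}$, and truncate $\phi,\psi$ at degree $q$. Through the relevant degrees,
\begin{align*}
\phi\circ F_0-F_0\phi-F_0\psi&=f\circ\Phi\circ(\id+\psi)+F_0\big(\phi\circ(\id+\psi)-\phi\big),\\
\phi\circ R_0-R_0\phi&=(R-R_0)\circ\Phi,\\
\mathrm{Lie}_\phi\,\omega&=-\phi^*\omega .
\end{align*}
The series $\psi$ is resonant, that is, it commutes with $F_0$. The first equation determines $\psi$ and the non-resonant part of $\phi$ from terms of lower degree. By (G1), the divisors are at least $N^{-C}$. The resonant part of $\phi$ has the form $(x_iu_i(I),y_iv_i(I))$. The second equation determines $u_i-v_i$. The coefficient of $dy_i\wedge dx_i$ in the third determines $\partial_{I_i}\big(I_i(u_i+v_i)\big)$.

Let $S(r)$ be the sum of $|c_\alpha|r^{|\alpha|-1}$ over all coefficients $c_\alpha$ of $\phi$ and $\psi$. For $r\le N^{-2}$, the three equations give
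\[
S(r)\le N^C\big(r+S(r)^2\big)\qquad\text{as long as }S(r)\le1/q .
\]
Since $S$ is continuous and $S(0)=0$, we get $S(r)\le2N^Cr$ for all $r$ below a suitable negative power of $N$. Let $\Phi_q$ and $\bar B$ be the truncations of $\Phi$ and $B^{-1}$. On a ball of radius $r=N^{-C}$, the maps $F,\bar B,\Phi_q$ then have a Lipschitz constant $L_1\in[2,C]$. By the Schwarz lemma,
\begin{equation}\label{defect}
|F\circ\Phi_q\circ\bar B(\zeta)-\Phi_q(\zeta)|\le Cr\,(|\zeta|/r)^{q+1}.
\end{equation}

\emph{Step 2: the jets along an axis.} We treat $\{y=0\}$; the other axis follows by reversal. Let $|x|\le r/8$ and $\Theta_n:=F^n\Phi_q\bar B^n$. On this axis $\bar B=F_0^{-1}$. If $\zeta$ is within $r(\mu/L_1)^{n+1}/8$ of $(x,0)$, then $|\bar B^i\zeta|\le\mu^ir/4$ for $i\le n+1$. By \eqref{defect}, the points $\Phi_q(\bar B^i\zeta)$ form a backward pseudo-orbit of $F$ with errors at most $Cr(\mu^i/4)^{q+1}$. For $C_1$ large, the orbits defining $\Theta_n$ and $\Theta_{n+1}$ thus stay in the ball, and
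\[
|\Theta_{n+1}(\zeta)-\Theta_n(\zeta)|\le CrL_1^n(\mu^n/4)^{q+1}.
\]
By Cauchy's estimates, again for $C_1$ large, the coefficients of $\Theta_n$ at $(x,0)$ of each degree $k\le M$ converge, and their limits are at most $(C/r)^k$.

The limits are the coefficients of $\Phi=F^n\Phi B^{-n}$. Indeed, $\bar B$ and $B^{-1}$ have the same $M$-jets along the axis, since the omitted terms have degree greater than $M$ in $I$. The $M$-jets of $\Phi$ and $\Phi_q$ at $B^{-n}(x,0)$ differ by $O(\mu^{n(q-M)})$ as $n\to\infty$. The compositions amplify this by $O(L_1^{n(2M+2)})$, and the product tends to $0$. As $D\Phi$ is symplectic, its inverse is bounded too. This proves tameness.

\emph{Step 3: dependence on the table.} Replace the graphs $f_i$ at the endpoints by $f_i+t(\tilde f_i-f_i)$, for complex $t$ with $|t|\le N^{-C_2}/\eps_*$. The resulting maps $F_t,R_t$ are holomorphic on a ball of radius $c/N$. They satisfy the same algebraic identities as $F,R$, and differ from them by at most $N^{C-C_2}$. For $C_2$ large, the fixed point and the linear normalization continue holomorphically in $t$, and the divisors through degree $q$ keep their lower bound. At $t=1$ we obtain the linear normalization of the second configuration, since the possible ones differ by signs.

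Steps 1 and 2 hold uniformly in $t$. So the limiting $M$-jet is holomorphic in $(t,x)$ and bounded by $N^{CM}$. Cauchy's estimates in $t$ and $x$ finish the proof.
\end{proof}

\subsection{Determination of jets by few parameters}

Choose times $j_-<-J$ and $j_+>J$, with $|j_\pm|\le C\log N$, at which the normal coordinates $\zeta_\pm$ of $w$ are small enough for Lemma \ref{lem:tail}. There are at most four cases for their parities, and we treat each separately. We divide the configurations into \emph{cells} by recording certain numbers up to an error $\eps$.

First record the lines, impact points and normals of $w,w'$ for $j_-\le j\le j_+$, and those of the orbits of $p,p'$. Record also $D\Phi(0)$, $D\Phi'(0)$ and $\zeta_\pm$. In each resulting class choose a reference configuration. Use its tangent planes to write the boundary germs of all members as graphs, denoted by $f_j$ and $f_j'$ at time $j$.

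For $k\in\T$, let $L_k$ be the differential at $z_0$ of the graph coordinate, in $\R^m$, of the $k$-th impact point. So $W_k$ consists of the linear forms which factor through $L_k$. Choose a unit vector $e_k\in W_k$ making the largest angle with $W_k'$. Write $e_k=\bar e_k\circ L_k$, and put $H_k:=\ker\bar e_k\subset\R^m$. Now record:
\begin{enumerate}[(a)]
\item the $N$-jets of the four graphs at the endpoints of $p$ and $p'$;
\item the $M$-jets of $f_j'$ for $j\in\E$;
\item the jets of order $\lfloor\sqrt N\rfloor$ of $f_j$ and $f_j'$ for $|j|\le J$;
\item for $k\in\T$, an orthonormal basis of $H_k$ and the $M$-jet of $f_k|_{H_k}$.
\end{enumerate}
Items (c), (d) and the first stage involve $o(M^m)$ numbers. All recorded numbers are at most $C^N$ in size. Hence the number of cells is at most
\begin{equation}\label{cells}
\eps^{-(4A^m+|\E|+o(1))M^m/m!}.
\end{equation}

Let $u_j\in S_0$ be the normal projections of the reference impact points of $w$. Let $U_1(g)$ list the $M$-jets of $g|_{S_0}$ at the $u_j$ with $|j|\le J$ and $j\notin\T$. Let $U_2(g)$ list those at the $u_k$ with $k\in\T$.

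\begin{lemma}\label{lem:main}
If two configurations in one cell satisfy $|U_1(g)-U_1(\tilde g)|\le\eps$, then $|U_2(g)-U_2(\tilde g)|\le\eps_*$.
\end{lemma}

\begin{proof}
\emph{Step 1: a closed loop.} Starting near $z_0$, follow $\D$ until time $j_+$ and apply $\Phi'\Phi^{-1}$. Follow $\D'$ backwards until time $j_-$ and apply $\Phi\Phi'^{-1}$. Then follow $\D$ until time $0$. Replace the charts by their Taylor polynomials of degree $M$ at $\zeta_\pm$, and call the composition $\Pi^0$. It is tame. By Proposition \ref{prop:formal}, its $M$-jet is that of the identity. The same holds for the loop $\tilde\Pi$ of the second configuration.

Call \emph{active} the collisions of $\D$ at times $k\in\T$, and those of $\D'$ at times $j\notin\E$ with $|j|\le J$. We index them by $a$. At every other collision of the loop, the two configurations have $\eps_*$-close boundary $M$-jets. For $|j|\le J$ this follows from the hypothesis and (b). For $|j|>J$ it follows from \eqref{J} and (a): on balls of radius $N^{-2c_2}$ around the endpoints, the graphs differ by at most $C\eps+(CN^{-2c_2})^N\le\eps_*$. This bound and Lemma \ref{lem:tail} show that the polynomials replacing the charts are $\eps_*$-close as well.

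At an active collision, expand the difference of the two graphs at the impact point of the first configuration. Let $P_a$ be its part of degrees in $(\sqrt N,M]$. Add $tP_a$, $0\le t\le1$, to the graph used in that factor of $\Pi^0$, for all $a$ at once. This gives uniformly tame maps $\Pi^t$ whose factors have the same base points and linear parts. The $(M-1)$-jet of a reflection depends only on the $M$-jet of the mirror, with Lipschitz constant $C^M$. By (c) and $(*)$, the $(M-1)$-jet of $\Pi^1$ is $\eps_*$-close to that of $\tilde\Pi$. Therefore
\begin{equation}\label{loop}
\text{the $(M-1)$-jet of }\Pi^1-\Pi^0\text{ is at most }\eps_* .
\end{equation}

\emph{Step 2: the variation of the loop.} Differentiate \eqref{exact} for a moving mirror. The field $(DT)^{-1}\partial_tT$ is Hamiltonian, and up to sign its Hamiltonian is
\[
\partial_tH-q^+\cdot\partial_t\theta^+=\partial_tX\cdot(\theta^+-\theta)=\big(\mathbf n_a\cdot(\theta^+-\theta)\big)\,P_a(\bar X).
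\]
Here $\mathbf n_a$ is the reference normal, and $\bar X$ is the graph coordinate of the impact point, centered at the base point.

Use Darboux coordinates $\zeta$ centered at $z_0$. Let $\|\cdot\|_r$ be the supremum on the complex ball of radius $r=N^{-C_3}$. The constants $C$ displayed in \eqref{upper} and \eqref{lower} will not depend on $C_3$. Composed with the initial part of the loop, $\bar X$ has a linear part $L_a$ with a right inverse of norm at most $N^C$. Put
\[
p_a:=P_a\circ L_a,\qquad S:=\sum_a\|p_a\|_r .
\]
Thus $p_a$ is a polynomial in the linear forms of the corresponding space $W_k$ or $W_j'$. On the ball of radius $2r$, the Hamiltonian pulled back to $z_0$ has the form
\[
\big(\rho_a+O(N^Cr)\big)\,p_a\big(\zeta+O(N^Cr^2)\big),\qquad c\le|\rho_a|\le2 ,
\]
where $\rho_a$ does not depend on $t$ and includes the sign coming from inverse factors.

Since $\deg p_a\le M$, Bernstein's inequality gives $\|p_a\|_{r(1+3/M)}\le e^3\|p_a\|_r$. So, for $C_3$ large, this Hamiltonian differs from $\rho_ap_a$ by at most $N^Cr\|p_a\|_r$ on the ball of radius $r(1+1/M)$. The gradients then differ by at most $N^C\|p_a\|_r$ on the ball of radius $r$. On that ball $D\Pi^t=\mathrm{Id}+O(N^Cr)$, and all partial compositions are symplectic up to a relative error $O(N^Cr)$. Integrating in $t$, we find that $\Pi^1-\Pi^0$ is the Hamiltonian field of $\sum\rho_ap_a$, up to an error $N^CS$.

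Denote homogeneous parts of degree $k$ by a superscript $(k)$. Taking such a part does not increase $\|\cdot\|_r$. By \eqref{loop},
\begin{equation}\label{upper}
\max_{k\le M}\Big\|\sum_a\rho_ap_a^{(k)}\Big\|_r\le\eps_*+N^Cr\,S .
\end{equation}

\emph{Step 3: almost orthogonality.} Give homogeneous polynomials of degree $k$ the Hilbert norm $|\cdot|$ of symmetric tensors. It is comparable to the supremum on the complex unit ball, up to a factor $k^C$. If $\pi\colon W\to W'$ is the orthogonal projection between two spaces of linear forms, then the orthogonal projection from $\mathrm{Sym}^kW$ to $\mathrm{Sym}^kW'$ is $\mathrm{Sym}^k\pi$.

By (T3) and \eqref{J}, the spaces attached to active collisions at different times make angles at least $N^{-1/8}$. For $k>\sqrt N$, the cosine of the angle between their $k$-th symmetric powers is thus at most
\[
\cos^k(N^{-1/8})\le\exp(-N^{1/4}/2).
\]

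It remains to consider the two active collisions at one time $j\in\T$. Let $a$ be the one belonging to $\D$. Write $p_a=p_a^\circ+\hat p_a$, where $p_a^\circ$ is a polynomial in the forms of $W_j\cap e_j^\perp$ and $\hat p_a$ is divisible by $e_j$. The polynomial $p_a^\circ$ is determined by $P_a|_{H_j}$, so it is at most $\eps_*$ by (d). Use an orthonormal basis of principal vectors of $W_j$ containing $e_j$. Every monomial of $\hat p_a$ contains $e_j$. By (T4), the cosine of the angle between $\hat p_a^{(k)}$ and $\mathrm{Sym}^kW_j'$ is therefore at most $\cos\sigma$.

Put $\hat p_a=p_a$ for the collisions of $\D'$. There are $O(\log N)$ active collisions, so
\[
\Big|\sum_a\rho_a\hat p_a^{(k)}\Big|^2\ge\big(1-\cos\sigma-o(1)\big)\sum_a\rho_a^2\,|\hat p_a^{(k)}|^2 .
\]
Summing over the degrees gives, for large $N$,
\begin{equation}\label{lower}
S\le\eps_*+N^C\max_{k\le M}\Big\|\sum_a\rho_ap_a^{(k)}\Big\|_r .
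\end{equation}

Now choose $C_3$ so large that the term $N^CrS$ of \eqref{upper} is absorbed by the left side of \eqref{lower}. We obtain $S\le\eps_*$. By Cauchy's estimates, the coefficients of every $P_a$ are at most $\eps_*$. Together with (c), this shows that $f_k$ and $\tilde f_k$ have $\eps_*$-close $M$-jets for $k\in\T$, which is the claim.
\end{proof}

\subsection{The Gaussian estimate}

\begin{proof}[Proof of Proposition \ref{prop:null}]
Fix a cell. We claim that every unit vector is $U_2(Y)$ for a polynomial $Y$ with $U_1(Y)=0$, of degree at most $CM\log N$ and with coefficients at most $N^{CM}$. For $k\in\T$, consider
\[
Z_k(x):=\prod_{|j|\le J,\ j\ne k}|x-u_j|^{2M}.
\]
By (T2), all these $u_j$ are at distance at least $c\sigma$ from $u_k$. Moreover, all but a bounded number of them are at distance at least $c$, the bound depending only on the type. Hence $|1/Z_k|\le N^{CM}$ on a complex ball of radius $c\sigma$ around $u_k$. Divide the desired jet at $u_k$ by $Z_k$, take the Taylor polynomial of degree $M$ in affine coordinates on the tangent plane of $S_0$, and multiply by $Z_k$. Summing over $k\in\T$ proves the claim.

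The vector of coefficients $(\gamma_\alpha)$ which represents $Y$ has $\ell^2$-norm at most $N^{CM}$. So $U_2$ maps the unit ball of $\ker U_1\subset\ell^2$ onto a set containing a ball of radius $N^{-CM}$. It follows that, conditionally on $U_1$, the Gaussian vector $U_2$ has standard deviation at least $N^{-CM}$ in every direction.

Consider the closure of the set of values of $(U_1,U_2)$ on the cell. By Lemma \ref{lem:main}, its fibers over $U_1$ have diameter at most $\eps_*$. The dimension of $U_2$ is $|\T|\binom{M+m}m$. So the functions $g$ occurring in the cell lie in an event of probability at most
\[
\big(\eps N^{C_4M}\big)^{|\T|\binom{M+m}m}.
\]
The constant $C_4$ does not depend on $A$, $\sigma$, $\T$ or $\E$. Choose $A\ge2C_4/c_2$, so that $\eps N^{C_4M}\le\eps^{1/2}$, and put $K(\nu):=9A^m$. By \eqref{cells}, the set in the proposition has outer measure at most
\[
\eps^{\left(\frac12|\T|-4A^m-|\E|-o(1)\right)M^m/m!}.
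\]
When $|\T|\ge3|\E|+K(\nu)$, this tends to $0$ as $N\to\infty$.
\end{proof}

\section{Proofs of the corollaries}

\subsection{Proof of Corollary \ref{corB}}

Let $\Lambda$ be the trapped set, and let $p$ lie on the $2$-periodic orbit between $\mathcal O_1$ and $\mathcal O_2$. Here $\mathsf K_0,\mathsf K_1>\mathrm{Id}$, so \eqref{mult} shows that $(\Lambda,p)$ is admissible. The coding gives a conjugacy which commutes with time reversal and preserves lengths.

By the proof of Theorem \ref{thmA} and Proposition \ref{prop:isom}, we may assume that $\mathcal O_1=\mathcal O_1'$, $\mathcal O_2=\mathcal O_2'$, and $\Psi=\id$ to infinite order at $p$. By Subsection \ref{ss:charts}, the same holds along the local invariant manifolds. For $j\ge3$, apply Proposition \ref{prop:formal} to the homoclinic orbit with code $\dots2121\,j\,1212\dots$. All its reflections but one take place on $\mathcal O_1\cup\mathcal O_2$. So the reflections on $\mathcal O_j$ and $\mathcal O_j'$ have the same Taylor series at a common line, and hence agree near it. A non-perpendicular line meets its reflection exactly at the impact point. Thus $\partial\mathcal O_j$ and $\partial\mathcal O_j'$ share an open set, and by analyticity they coincide.\qed

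\subsection{Proof of Corollary \ref{corC}}

By Theorem \ref{thmA}, it suffices to produce the admissible pair. We apply Sard's theorem in finite-dimensional polynomial families, as in Lemma \ref{lem:generic}. Tilting and moving the boundary at the endpoints shows that, almost surely, all $2$-periodic orbits are non-degenerate and have distinct lengths. So there is a unique diameter $p$, and it is a non-degenerate maximum of the distance. Then $\mathsf K_0,\mathsf K_1$ are negative definite and all $\kappa_i>1$. By \eqref{mult}, $p$ is hyperbolic with real multipliers. As in the proof of (G1), it is almost surely non-resonant.

We now use the classical variational construction of homoclinic orbits. Take a longest inscribed closed polygon with $2n+1$ vertices. Its length is at least $2n\ell$, so the sum of $\ell-|\text{side}|$ over its sides is at most $\ell$. Hence only boundedly many sides lie outside a given neighborhood of the diameter. Pass to a subsequence in which these sides form finitely many bounded clusters, and take a limit centered at each cluster. In each limit, every vertex maximizes the sum of the distances to its neighbors. So each limit is a billiard orbit, asymptotic to the orbit of $p$ in both directions. Since $2n+1$ is odd, at least one limit $w$ changes parity: the end of the diameter approached at even times in the past is approached at odd times in the future. In particular, $w$ is homoclinic and not symmetric.

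Any such orbit is almost surely transverse. Indeed, suppose that an impact point far back in its past were hit a second time. The second visit would lie far in the future. Since $X$ embeds the local unstable manifold, the reverse of the second collision would equal the first, and $w$ would be symmetric. So the point is hit only once. Tilting the boundary there displaces the unstable manifold by an arbitrary vector of $V$, relative to the stable one. As $V$ is complementary to $E^u$, parametric transversality applies.

Finally, the orbits obtained by concatenating $w$ and $\I(w)$ with sufficiently long passages form, together with their limits, a horseshoe. It contains $p$ and is invariant under $\I$.\qed

\end{document}
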